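\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{RestateMain}{Theorem \ref{main}}
\newtheorem*{RestateAxes}{Corollary \ref{axes}}
\newtheorem*{RestateBdry}{Corollary \ref{bdry}}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\T}{\mathcal T}
\newcommand{\J}{\mathcal J}
\newcommand{\N}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sn}{sn}

\title{The curve graph has a CAT$(-1)$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the curve graph of any orientable finite-type surface of complexity at least two is equivariantly quasi-isometric to a complete $\CAT(-1)$ space. In this space each pseudo-Anosov has exactly one axis and each reducible subgroup fixes a point.

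The argument does not use the hyperbolicity theorem of Masur--Minsky, and so gives a new proof of it.

The space is obtained from a thick part of Teichm\"uller space by collapsing twist directions and attaching hyperbolic cones, one for each subsurface.
\end{abstract}

\maketitle

\section{Introduction}

Masur--Minsky \cite{MM99} proved that the curve graph $\mathcal C^1(S)$ is hyperbolic, and much of what is known about the geometry of the mapping class group $\MCG(S)$ rests on their theorem. The negative curvature here is only coarse: two curves may be joined by infinitely many geodesics. The usual substitute for uniqueness is the theory of tight geodesics \cite{MM00,Bow08}, made effective by Webb \cite{Webb15}.

Here we show that the coarse negative curvature can be replaced by an actual curvature bound, without losing any of the symmetry.

\subsection{A CAT$(-1)$ model}
Our conventions are in Section \ref{sec:background}.

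\begin{RestateMain}
Suppose $\xi(S)\geq2$. Then $\MCG(S)$ acts isometrically, with compact quotient, on a complete $\CAT(-1)$ space $X(S)$, and there is an equivariant quasi-isometry $\mathcal C^0(S)\to X(S)$.
\end{RestateMain}

The curve complex cannot carry such a metric, since it is not contractible \cite{Harer}. Masur--Minsky \cite[p.~104]{MM99} asked whether the arc-and-curve complex has a $\CAT(\kappa)$ metric with $\kappa\le0$. Webb \cite{Webb20} showed that almost all arc complexes, though contractible and hyperbolic, have no $\CAT(0)$ metric with finitely many shapes. The Weil--Petersson completion of Teichm\"uller space is $\CAT(0)$, but it is quasi-isometric to the pants graph \cite{Brock} and is not hyperbolic when $\xi(S)\ge3$ \cite{BF}. For the group itself, Petyt \cite{Petyt} found a quasi-isometry to a $\CAT(0)$ cube complex, which is not equivariant, and Durham--Minsky--Sisto \cite{DMS} found asymptotically $\CAT(0)$ metrics. Bridson \cite{Bridson} gives restrictions on $\CAT(0)$ actions. We know of no earlier non-elementary action on a $\CAT(-1)$ space for the mapping class group of a closed surface of large genus. Hyperbolicity should not be expected to supply such a model by itself: a hyperbolic group with no geometric $\CAT(0)$ action has recently been announced \cite{OAI}.

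\subsection{Axes and stable lengths}
In the curve graph, a uniform power of each pseudo-Anosov preserves a geodesic \cite{Bow08,Webb15}. In $X(S)$ no power is needed and there is no choice of geodesic.

\begin{RestateAxes}
The action on $X(S)$ is non-elementary and acylindrical. Each pseudo-Anosov preserves a unique geodesic line, and translates along it by its stable length on $\mathcal C^1(S)$, up to a factor bounded in terms of $S$. Each finite or reducible subgroup fixes a point.
\end{RestateAxes}

\subsection{Ending laminations and convex cocompactness}
Two analogies with Kleinian groups become literal.

\begin{RestateBdry}
The ending lamination space $\mathcal{EL}(S)$ has a compatible metric whose cross-ratio is preserved exactly by $\MCG(S)$. Every convex cocompact subgroup of $\MCG(S)$ acts on a complete $\CAT(-1)$ space with orbit map a quasi-isometric embedding.
\end{RestateBdry}

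Our constants come from compactness, and $X(S)$ is not polyhedral.

\begin{question}
Can the quasi-isometry constants be made independent of $S$? Does the free factor complex have an equivariant $\CAT(-1)$ model?
\end{question}

\subsection{The construction}
Cut Teichm\"uller space along the hypersurfaces where a curve has length $\eps$. In Sections \ref{sec:wp} and \ref{sec:twist} we alter the Weil--Petersson metric and collapse the twists about very short curves. The result is negatively curved, its faces are strictly concave, and each face is \emph{exactly} a product of smaller spaces of the same kind. These products contain flat planes. In Section \ref{sec:cones} we bend the flat planes by attaching a cone to every factor, with a radius that grows rapidly with the complexity of the factor. The cones overlap, and the heart of the proof, in Section \ref{sec:corners}, is that no positive curvature is created where they meet.

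Filling by warped cones goes back to the $2\pi$ theorem of Gromov--Thurston; see Fujiwara--Manning \cite{FM} and Kelln--Manning \cite{KM}, where the boundary components being filled are disjoint. The collapse is a Cheeger deformation \cite{Cheeger}. Along a single smooth face our gluing is of the type studied by Kosovski\u\i\ \cite{Kos}, and the use of obtuse angles at corners follows Moussong \cite{Moussong}.

\section{Background}\label{sec:background}

Let $S$ be orientable of genus $g$ with $n$ punctures, and assume $\xi(S)=3g+n-3\ge2$. Mapping classes may reverse orientation. Curves are essential, non-peripheral, simple and taken up to isotopy. We give the set $\mathcal C^0(S)$ of curves the metric of the curve graph. Multicurves may be empty.

A \emph{piece} of a multicurve $\sigma$ is a component of $S-\sigma$, and a \emph{subsurface} is a piece of some multicurve. The subsurfaces $Y$ with $\partial Y\subset\sigma$ correspond to the connected subgraphs of the dual graph of $\sigma$. An edge lies in $\partial Y$ when it meets the subgraph but does not belong to it. Two subsurfaces \emph{overlap} if they are neither disjoint nor nested. If $Y\subsetneq Y'$ then $\xi(Y)<\xi(Y')$.

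From \cite{BH,AKP} we use the Cartan--Hadamard theorem, Alexandrov's patchwork, and Reshetnyak's gluing and majorization theorems. We also use the following facts.
\begin{itemize}
\item The $\CAT(\kappa)$ four-point condition passes to pointwise limits of metrics, and characterizes $\CAT(\kappa)$ spaces among complete length spaces.
\item The downward gradient flow of a convex Lipschitz function on a complete $\CAT(\kappa)$ space exists and does not increase lengths of paths.
\item A convex polyhedron with any smooth Riemannian metric is locally $\CAT(\kappa)$ for some $\kappa$ in its path metric, and its geodesics are $C^{1,1}$ \cite{Lyt}. By first variation, their acceleration lies almost everywhere in the outward normal cone.
\item The curvature operator of a warped product $g_B+\sum f_i^2g_i$ is block diagonal. It is that of $B$ on $\Lambda^2TB$, it is $-\Hess f_i/f_i$ between the base and the $i$th fibre, and it is $-\la\nabla f_i,\nabla f_j\ra/f_if_j$ between distinct fibres. Planes in the $i$th fibre have curvature $(\sec_i-|\nabla f_i|^2)/f_i^2$.
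\end{itemize}

The first lemma lets us take limits of local curvature bounds.

\begin{lem}\label{ball}
Let $B$ be a complete closed ball of radius $\rho$ in a length space, with locally $\CAT(\kappa)$ interior. Suppose $B$ contracts to its centre through maps that fix the centre and multiply lengths by at most $C$. Then the concentric ball of some radius $\rho'(\rho,C,\max(\kappa,1))>0$ is $\CAT(\kappa)$.
\end{lem}

\begin{proof}
A short local geodesic deforms uniquely and continuously when its endpoints move, and its length grows no faster than they move; see \cite[II.4]{BH} and \cite{AKP}. By drawing one endpoint along a short path near the centre, we assign to the path a local geodesic that is no longer and has the same endpoints. This assignment is continuous and fixes local geodesics. Apply the contraction to two short paths with common endpoints. The set of times at which their local geodesics agree is open, closed and non-empty. So near the centre geodesics exist, are unique and vary continuously. Now use Alexandrov's patchwork.
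\end{proof}

The second turns an arbitrary curvature bound into a sharp one. Its proof adapts the Jacobi field argument of Alexander--Berg--Bishop \cite{ABB}.

\begin{lem}\label{improve}
Let $\kappa<\kappa'$ and let $X$ be $\CAT(\kappa')$, with diameter less than $\pi/2\sqrt{\kappa'}$ if $\kappa'>0$. Let $P_1,P_2,\dots\subset X$ be $\CAT(\kappa)$ in the restricted metric. Suppose that on each geodesic, almost every time has a neighbourhood mapping into a single $P_i$. Then $X$ is $\CAT(\kappa)$.
\end{lem}

\begin{proof}
Let $c$ be a unit speed geodesic missing a point $o$. Let $\gamma_s$ be the unit speed geodesic from $o$ to $c(s)$, let $L(s)$ be its length, and put $A(s)=\angle_o(\gamma_0,\gamma_s)$. Both functions are Lipschitz. Write $\sn_\kappa$ for the solution of $y''+\kappa y=0$, $y(0)=0$, $y'(0)=1$. It suffices to show that almost everywhere
\begin{equation}\label{angle}|A'|\le\sqrt{1-L'^2}\,/\sn_\kappa L.\end{equation}
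Indeed, in the model plane the curve with polar radius $L$ and this angular speed has unit speed. It therefore sweeps out at most the comparison angle.

A finite list of pairs $(I,P_i)$, with $I$ a rational interval, defines the set of $s$ for which $\gamma_s(I)\subset P_i$ for each pair. Discard the countably many $s$ that are isolated in one of these sets, and those where $A$ or $L$ is not differentiable. For any remaining $s$ there is a sequence $s_k\to s$, $s_k\neq s$, such that each inclusion $\gamma_s(I)\subset P_i$ holds for $\gamma_{s_k}$ when $k$ is large. For $t<L(s)$ let $J(t)$ be an ultralimit of $d(\gamma_s(t),\gamma_{s_k}(t))/|s-s_k|$. Comparison with curvature $\kappa'$ gives
\begin{equation}\label{sandwich}|A'|\le J(t)/\sn_{\kappa'}t\le\sqrt{1-L'^2}\,/\sn_{\kappa'}L.\end{equation}

Majorize the thin quadrilateral between $\gamma_s(I)$ and $\gamma_{s_k}(I)$. Its long sides have length $|I|$, and its diagonals are at least as long, as one sees by measuring distance from $o$. So in the model quadrilateral the long sides differ, to first order, by a normal Jacobi field. Hence $J''+\kappa'J\ge0$ in the sense of distributions. If $\gamma_s(I)\subset P_i$ we may majorize inside $P_i$, and get $J''+\kappa J\ge0$ in $I$. Thus the measure $J''+\kappa J$ has absolutely continuous negative part, and it is non-negative on an open set of full measure. It is therefore non-negative, and $J/\sn_\kappa$ is non-decreasing. Using \eqref{sandwich} as $t\to0$ and as $t\to L$ gives \eqref{angle}.
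\end{proof}

\section{Weil--Petersson geometry of short curves}\label{sec:wp}

We show here that a very small change to the Weil--Petersson metric makes the faces of the thick part into products, modulo twists.

For a subsurface $Z$, let $\T_Z$ be the space of marked hyperbolic structures on $Z$ with cusps at the punctures, geodesic boundary of length $\eps$, and all curves of length at least $\eps$. It is a manifold with corners on which the stabilizer of $Z$ acts cocompactly. The space $\T_S$ is contractible \cite{Harer,JW}.

A curve is \emph{short} if its length is at most $N\eps$, where $N$ is the absolute constant of Lemma \ref{profile}. Our estimates hold equally with $2N$ in place of $N$, and are uniform as $\eps\to0$. A quantity is \emph{negligible} if it is $O(\eps^k)$ for every $k$, and $\approx$ means equality up to a negligible error.

We use Fenchel--Nielsen coordinates for pants decompositions of bounded length, measuring twists as angles. A tensor is \emph{tame} if each of its coordinate derivatives is bounded by some power of $1/\eps$. By the Landau--Kolmogorov inequality, all derivatives of a tame negligible tensor are negligible.

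\begin{lem}\label{tame}
The Weil--Petersson metric on $\T_S$ and its inverse are tame.
\end{lem}

\begin{proof}
A surface in $\T_S$ is assembled from right-angled hexagons, possibly with ideal vertices. Away from the cusps they have diameter $O(\log(1/\eps))$, and their sides are elementary functions of the coordinates. So near any point we may represent $\T_S$ by hyperbolic metrics on a fixed surface, constant far out in the cusps, whose derivatives are polynomially bounded in $1/\eps$. Up to a constant, the squared norm of a variation $k$ of the metric $g$ is the minimum, over vector fields $W$, of the squared $L^2$ norm of the trace-free part of $k-\mathcal L_Wg$. By Bochner's formula this problem is uniformly coercive on $H^1$. Differentiating its Euler--Lagrange equation gives polynomial bounds on all derivatives of the minimum. The inverse is then tame because the K\"ahler form is a constant multiple of $\sum\ell_\alpha\,d\ell_\alpha\wedge d\theta_\alpha$ \cite{WolBook}.
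\end{proof}

Tangent vectors are harmonic Beltrami differentials, with $\|\mu\|^2=\int|\mu|^2$. Write $(\cdot,\cdot)$ for the integral pairing, $D=2(2-\Delta)^{-1}$, and $[\alpha]$ for arclength measure on the geodesic $\alpha$. Let $P_\alpha(\mu)=\int_\alpha\mu\,ds$, where $\mu$ is written in the unit frame along $\alpha$, so that $d\ell_\alpha=\operatorname{Re}P_\alpha$. For orthonormal $\mu,\nu$ put $\bar\mu\nu=a+ib$. If $\alpha,\beta$ are disjoint or equal, then
\begin{align}
\la\nabla\ell_\alpha,\nabla\ell_\beta\ra&=(D[\alpha],[\beta]),\label{riera}\\
\Hess\ell_\alpha(\mu,\mu)&=(D|\mu|^2,[\alpha])+\int_\alpha\operatorname{Im}\mu\;(1-\partial_s^2)^{-1}\operatorname{Im}\mu\,ds,\label{wolf}\\
-\sec(\mu,\nu)&=(D|\mu|^2,|\nu|^2)-(Da,a)+3(Db,b).\label{tw}
\end{align}
These formulas are due to Riera \cite{Riera}, to Wolf \cite[Theorem 1.1]{Wolf}, whose derivation is the same with cusps, and to Tromba and Wolpert \cite{Tromba,Wol86}. To recognize the first, note that $D[\alpha]$ lifts to the sum over lifts of $\alpha$ of
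\[U(\rho)=\tfrac2\pi\big(1-|\sinh\rho|\operatorname{arccot}|\sinh\rho|\big)=O(e^{-2|\rho|}),\]
where $\rho$ is signed distance to the lift. The integral of $U$ over a disjoint line at distance $\cosh^{-1}u$ is Riera's summand $\frac2\pi(u\log\frac{u+1}{u-1}-2)$.

The field $V_\alpha=i\,\ell_\alpha\nabla\ell_\alpha$ is a constant multiple of $\partial/\partial\theta_\alpha$ \cite{WolBook}. Put
\[\omega_\alpha=\ell_\alpha^{-1}(d\ell_\alpha\wedge V_\alpha^\flat)(\mu,\nu)=\operatorname{Im}\big(\overline{P_\alpha(\mu)}P_\alpha(\nu)\big).\]

The \emph{neck} of a short curve is the part of its collar where the circles $\rho=\mathrm{const}$ have length at most $\sqrt\eps$. On either side of it lies an annulus of modulus comparable to $\eps^{-1/2}$. Laurent expansion therefore gives
\begin{equation}\label{neck}\mu\approx\ell_\alpha^{-1}P_\alpha(\mu)\sech^2\rho\quad\text{on the neck.}\end{equation}
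Likewise $\mu\approx0$ beyond the horocycles of length $\sqrt\eps$. By \eqref{wolf}, the Hessian of $\ell_\alpha^2/2$ is $\approx\ell_\alpha(D|\mu|^2,[\alpha])+|P_\alpha(\mu)|^2$. The metric is K\"ahler, so
\begin{equation}\label{killing}\la\nabla_\mu V_\alpha,\nu\ra\approx\ell_\alpha(Db,[\alpha])+\omega_\alpha,\end{equation}
and the symmetric part of $\nabla V_\alpha$ is negligible.

Let $\T^\tau\subset\T_S$ be the face where the curves of $\tau$ have length $\eps$. Its quotient by the twist flows about $\tau$ is $\prod\T_Z$, over the pieces $Z$ of $\tau$. The horizontal space is $\mathcal H_\tau=\{\mu:P_\alpha(\mu)=0,\ \alpha\in\tau\}$. Write $\mu_Z$ for the image of $\mu$ in $T\T_Z$.

\begin{lem}\label{split}
There are quadratic forms $q_Z$ on $T\T_Z$ such that $\int_Z|\mu|^2\approx q_Z(\mu_Z)$ whenever $Z$ is a piece of $\tau$ and $\mu\in\mathcal H_\tau$ is a unit vector.
\end{lem}

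\begin{proof}
Given $\zeta\in T\T_Z$, consider the bounded infinitesimal deformations of the hyperbolic metric on $Z$ that represent $\zeta$ and vanish near $\partial Z$. Let $q_Z(\zeta)$ be the infimum of the squared $L^2$ norms of their Beltrami differentials. Such deformations of the pieces glue together. Harmonic representatives and horizontal lifts minimize the norm, so $\|\mu\|^2\le\sum q_Z(\mu_Z)$.

By \eqref{neck}, the deformation defined by $\mu$ is negligible on the $2$-neighbourhood of $\alpha\in\tau$. It preserves $\ell_\alpha$, so on this annulus it is the Lie derivative of the metric along a vector field. This field can be taken negligible: solve on the universal cover, and correct the holonomy by a Killing field at the cost of a factor $O(1/\eps)$. Cut off the field and subtract its Lie derivative. The new deformation vanishes near $\tau$, so $q_Z(\mu_Z)$ exceeds $\int_Z|\mu|^2$ at most negligibly. The two inequalities prove the lemma.
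\end{proof}

Average the Weil--Petersson metric over a full twist about each short curve, cutting off between lengths $N\eps$ and $2N\eps$. These operations commute, and by \eqref{killing} they change the metric negligibly. The averaged metric induces a quotient metric $h'_\tau$ on each $\prod\T_Z$.

\begin{prop}\label{straight}
There are tame Riemannian metrics $h_Z$ on the $\T_Z$, equivariant under $\MCG(S)$, such that:
\begin{enumerate}
\item $V_\alpha$ is Killing wherever $\alpha$ is short;
\item the quotient of the face $\{\ell_\alpha=\eps\}\subset\T_Z$ by $V_\alpha$ is the product of the $h_{Z'}$ over the components $Z'$ of $Z-\alpha$;
\item $h'_\tau\approx\sum h_Z$, together with all derivatives.
\end{enumerate}
\end{prop}

\begin{proof}
For one $Z$ in each orbit, restrict $h'_{\partial Z}$ to a slice $\T_Z\times\{\text{point}\}$. This metric is invariant under mapping classes supported in $Z$. A finite average makes it invariant under the stabilizer of $Z$. Then (1) holds, and (3) follows from Lemmas \ref{tame} and \ref{split}. In particular (2) holds up to a negligible error, which we remove by induction on $\xi(Z)$.

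The compactified moduli space of $Z$ is covered by boundedly many Fenchel--Nielsen orbifold charts, with tame bump functions. Each chart has a multicurve $\sigma$ containing all curves that are short in it, and the chart and its bump function are invariant under twisting about $\sigma$. In such a chart, record a metric by three data: the quotient metric modulo the $V_\alpha$ with $\alpha\in\sigma$, the orthogonal projection onto their span, and the \emph{inverse} of their Gram matrix.

In these terms, (2) prescribes on $\{\ell_\alpha=\eps\}$ those coordinate entries that carry no index $\alpha$. By induction the prescriptions agree where faces meet. Extend the discrepancy $e$ of an entry from the faces where it is prescribed by $\sum(-1)^{|\tau|+1}e|_{\ell_\tau=\eps}$, summed over the non-empty sets $\tau$ of those faces. This correction is tame and negligible, and it respects (1). Average it over the finite group of the chart, multiply by the bump function, and add it to the data. Condition (2) is affine in the data, so it now holds where the bump function is $1$, and persists wherever it held before. Treat the charts in turn.
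\end{proof}

\begin{lem}\label{est}
Let $\mu,\nu$ be orthonormal for $h_Z$, let $\alpha,\beta$ range over the short curves in $Z$, and put $u_\alpha=\pi\omega_\alpha^2/2\ell_\alpha^3$. Then for some $C=C(S)$:
\begin{enumerate}
\item $\sec(\mu,\nu)\le-\eps^C$, $\ \Hess\ell_\alpha\ge\eps^Ch_Z$ and $\la\nabla\ell_\alpha,\nabla\ell_\beta\ra\ge\eps^C$;
\item the Gram matrix of the $V_\alpha$ is $\operatorname{diag}(2\ell_\alpha^3/\pi)+o(\eps^3)$;
\item $|\sec(\mu,\nu)|\ge(\frac32-o(1))\sum u_\alpha$;
\item $(\la\nabla_\mu V_\alpha,\nu\ra-\frac32\omega_\alpha)^2=o(\eps^3|\sec(\mu,\nu)|)$.
\end{enumerate}
\end{lem}

For the Weil--Petersson metric itself, the curvature bound in (1) is due to Wolpert \cite{Wol19}.

\begin{proof}
Let $\tau=\partial Z$ and lift $\mu,\nu$ to $\mathcal H_\tau$. Let $Z_0$ be $Z$ with the necks of $\tau$ and the cusps beyond length $\sqrt\eps$ removed. By Lemma \ref{split} and \eqref{neck}, $\mu$ and $\nu$ are negligible outside $Z_0$. Let $(M^{\gamma\gamma'})$ be the inverse of the matrix $(D[\gamma],[\gamma'])$, where $\gamma,\gamma'\in\tau$, and define
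\[D_\tau u=Du-\sum M^{\gamma\gamma'}(Du,[\gamma])\,D[\gamma'].\]

Up to negligible errors, \eqref{riera}, \eqref{wolf}, \eqref{tw} and \eqref{killing} hold for $h_Z$ with $D_\tau$ in place of $D$. For \eqref{riera} and \eqref{wolf}, subtract the part of $\nabla\ell_\alpha$ normal to $\T^\tau$. For \eqref{killing}, subtract the vertical part of $V_\alpha^\flat$ and take the exterior derivative. For \eqref{tw}, the Gauss equation with \eqref{wolf} corrects the first two terms, and O'Neill's formula with \eqref{killing} corrects the third.

Suppose $u$ is polynomially bounded and negligible outside $Z_0$, or $u=[\alpha]$. Then $D_\tau u$ has mean zero on each curve of $\tau$. Its other Fourier modes there are negligible, since they decay across the neck. By the maximum principle $D_\tau u\approx D_Zu$, where $D_Z$ is $2(2-\Delta)^{-1}$ on $Z$ with Dirichlet boundary conditions. The kernel of $D_Z$ is positive. It is at least a power of $\eps$ on $Z_0\times Z_0$, by Harnack's inequality along paths of length $O(\log(1/\eps))$.

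The first two terms of \eqref{tw} now give the integral of this kernel against
\[\tfrac12\big(|\mu(z)\nu(w)|^2+|\mu(w)\nu(z)|^2\big)-a(z)a(w)\ \ge\ |b(z)b(w)|.\]
The left side has total integral $\approx1$. This proves (1). It also shows that $|\sec|\ge4B$ up to a negligible error, where $B=(D_Zb,b)$. By (1), negligible errors are harmless from now on.

Let $\chi(\rho)$ cut off within distance $1$ of the ends of the neck of $\alpha$. By \eqref{neck}, $b\approx\omega_\alpha\ell_\alpha^{-2}\sech^4\rho$ on the neck. We have $D^{-1}\sech^2\rho=2\sech^4\rho$ and $\int\sech^5\rho\,d\rho=3\pi/8$. The functions $\psi_\alpha=\chi\sech^2\rho$ have disjoint supports, so Bessel's inequality gives
\[B\ge\sum\frac{(b,\psi_\alpha)^2}{(D^{-1}\psi_\alpha,\psi_\alpha)}=\big(\tfrac38-o(1)\big)\sum u_\alpha.\]
This proves (3).

Finally, $D^{-1}(\chi U)=[\alpha]+e_\alpha$, where $e_\alpha$ is supported on a set of area $O(\sqrt\eps)$ on which $e_\alpha$ and $U$ are $O(\eps)$. Thus $D_Z[\alpha]=\chi U-D_Ze_\alpha$, which gives (2). Also $\ell_\alpha(b,\chi U)=(\frac12+o(1))\omega_\alpha$ and $(b,D_Ze_\alpha)^2\le B\|e_\alpha\|^2=o(\eps B)$. Together with \eqref{killing} and (3), these give (4).
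\end{proof}

\section{Collapsing twists}\label{sec:twist}

Next we shrink each twist direction to nothing before its curve reaches length $\eps$, so that the faces themselves become products.

\begin{lem}\label{profile}
For some $N$ there is a smooth convex $\Phi\colon[0,N)\to[0,\infty)$, vanishing exactly on $[0,2]$, such that $\Phi^{-2}$ extends smoothly by zero past $N$. Moreover, on $(2,N)$ the functions $k=x\Phi'/\Phi$ and $q=\pi\Phi^2/2x^3$ satisfy $k\ge2$ and
\begin{equation}\label{ode}3.1\,\frac{(k-\frac32)^2}{1+q}\le1+\frac{x^2\Phi''}{q\,\Phi}.\end{equation}
Both inequalities also hold on $[1,3]$ for $\Phi+\lambda x^2$ when $\lambda>0$ is small.
\end{lem}

\begin{proof}
Let $h$ be smooth, convex, zero exactly on $[0,2]$, and equal to $x-3$ for $x\ge4$. Let $\Psi$ be smooth and convex on $[0,1)$, equal to $1$ on $[0,\frac12]$ and to $e^{1/(1-t)}$ near $1$. Put $\Phi=a\,h^2\,\Psi(x/N)$, with $N\ge400$ and $a$ so small that $q<1/20$ for $x\le200$.

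On that range $\sqrt\Phi$ is convex, as is $\sqrt{\Phi+\lambda x^2}$. So $x^2\Phi''/\Phi\ge k^2/2$, and \eqref{ode} follows. For $200\le x\le N/2$ we have $k<2.04$, so the left side is less than $1$. For $x\ge N/2$ it is $O(k^2/q)=O(1/a^2N)$, because $\Psi'/\Psi^2$ is bounded. Take $N$ large.
\end{proof}

Put $f_\alpha=\eps^{3/2}\Phi(\ell_\alpha/\eps)$. Summing over the curves with $\ell_\alpha<N\eps$, define
\[g_Z(\zeta,\zeta)=\min_{(c_\alpha)}\Big\{\big|\zeta-\sum c_\alpha V_\alpha\big|_{h_Z}^2+\sum f_\alpha^2c_\alpha^2\Big\}.\]
This form vanishes on $V_\alpha$ where $\ell_\alpha\le2\eps$. Let $X_Z$ be the metric space associated with its path pseudometric. Small closed balls are complete, since a twist coordinate of a Cauchy sequence can fail to converge only if it is null at the limit. By cocompactness $X_Z$ is complete.

Given $x\in\T_Z$, take a small neighbourhood of its orbit under the twist flows of the curves of length at most $2\eps$. Divide out the flows of those with $\ell_\alpha(x)<2\eps$. For those with $\ell_\alpha(x)=2\eps$, replace $\Phi$ by $\Phi+\lambda(\cdot)^2$. The result is a smooth Riemannian manifold with corners, which we call a \emph{smoothing} of $X_Z$ at $x$. Its metric decreases to $g_Z$ as $\lambda\to0$.

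A smoothing is bi-Lipschitz, uniformly in $\lambda$, to $\sum f_\alpha^2d\theta_\alpha^2$ plus a Euclidean metric in the other coordinates. Scaling the coordinates towards $x$ is therefore uniformly Lipschitz. So Lemma \ref{ball} carries local curvature bounds to the limit $\lambda\to0$, both here and for the warped products below.

\begin{prop}\label{core}
If $\eps$ is small, there is $c_0>0$ such that in every smoothing of every $X_Z$:
\begin{enumerate}
\item the sectional curvature is at most $-c_0$;
\item $\Hess\ell_\alpha\ge c_0g_Z$ where $\ell_\alpha<2\eps$;
\item the Gram matrix of these $\nabla\ell_\alpha$ has entries and eigenvalues in $[c_0,1/c_0]$;
\item the face $\{\ell_\alpha=\eps\}$ is the product of the corresponding smoothings of the $X_{Z'}$, over the components $Z'$ of $Z-\alpha$.
\end{enumerate}
\end{prop}

\begin{proof}
The smoothing is the quotient of the warped product $h_Z+\sum f_\alpha^2dc_\alpha^2$ by the Killing fields $W_\alpha=V_\alpha-\partial/\partial c_\alpha$. When $f_\alpha\equiv0$ we omit $c_\alpha$. Part (4) follows from Proposition \ref{straight}. Products of gradients of twist-invariant functions are unchanged, so (3) follows from Lemma \ref{est}(1) and compactness. Upstairs, the Hessian of $\ell_\alpha$ is $\Hess_{h_Z}\ell_\alpha+\sum f_\beta\la\nabla f_\beta,\nabla\ell_\alpha\ra dc_\beta^2$. Since $k\ge2$, this gives (2).

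For (1), let $X,Y$ be horizontal, with components $\mu,\nu$ in $T\T_Z$. Every term below depends only on $X\wedge Y$. We extend the notation of Lemma \ref{est} by homogeneity, and write $\mathcal R=\sec(\mu,\nu)|\mu\wedge\nu|^2$. Horizontality says that $f_\alpha^2dc_\alpha=V_\alpha^\flat$ on $X$ and $Y$. In particular $\omega_\alpha=0$ if $f_\alpha\equiv0$, and
\[\la\nabla_XW_\alpha,Y\ra=\tfrac12dW_\alpha^\flat(X,Y)=\la\nabla_\mu V_\alpha,\nu\ra-k_\alpha\omega_\alpha.\]
By Lemma \ref{est}(2) and (4), O'Neill's term is at most
\[3.1\sum\frac{(k_\alpha-\frac32)^2}{1+q_\alpha}u_\alpha+o(|\mathcal R|).\]
With $\zeta_\alpha=dc_\alpha(X)\nu-dc_\alpha(Y)\mu$, the curvature upstairs is
\[\mathcal R-\sum f_\alpha f''_\alpha\,d\ell_\alpha(\zeta_\alpha)^2-\mathcal W,\]
where primes denote derivatives in $\ell_\alpha$ and
\[\mathcal W=\sum f_\alpha f_\alpha'\Hess\ell_\alpha(\zeta_\alpha,\zeta_\alpha)+\sum_{\alpha<\beta}f_\alpha f_\beta\la\nabla f_\alpha,\nabla f_\beta\ra(dc_\alpha\wedge dc_\beta)(X,Y)^2.\]
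We have $|d\ell_\alpha(\zeta_\alpha)|=\ell_\alpha|\omega_\alpha|/f_\alpha^2$, so the middle sum is $\sum u_\alpha\ell_\alpha^2f_\alpha''/q_\alpha f_\alpha$. By \eqref{ode} and Lemma \ref{est}(3), the curvature downstairs is at most
\[\mathcal R+\sum u_\alpha+o(|\mathcal R|)-\mathcal W\le\tfrac14\mathcal R-\mathcal W.\]
By Lemma \ref{est}(1) and $k\ge2$, this is at most $-c_0|X\wedge Y|^2$.
\end{proof}

Fix $\eps$ and $c_0$ for the rest of the paper.

\section{Attaching cones}\label{sec:cones}

We can now define the space. Choose $c>0$ small in terms of $c_0$ and $S$, and then $R$ large. Constants in $O(1/R)$ depend only on $S$, $\eps$ and $c$. Put $m_Y=R^{2\xi(Y)+2}$.

For a multicurve $\sigma$, let $\mathcal Y_\sigma$ be the set of subsurfaces $Y\ne S$ with $\partial Y\subset\sigma$. Let $E_\sigma$ be the vector space with basis $b_S$ and $b_Y$, $Y\in\mathcal Y_\sigma$. Give it the symmetric form with $\la b_S,b_S\ra=-m_S$ and, for $Y\neq S$,
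\[\la b_Y,b_{Y'}\ra=\begin{cases}m_Y&\text{if }Y\subseteq Y',\\0&\text{if $Y$ and $Y'$ are disjoint},\\-c\sqrt{m_Ym_{Y'}}&\text{if $Y$ and $Y'$ overlap}.\end{cases}\]
In the basis $b_Y/\sqrt{m_Y}$ the off-diagonal entries are small, so the form is Lorentzian. Define linear functions $s_Y$ by $v=s_Sb_S-\sum_{Y\ne S}s_Yb_Y$. For a piece $Z$ of $\sigma$ put
\[a_Z=s_S-\sum_{Z\subseteq Y\ne S}s_Y.\]
A piece overlaps nothing in $\mathcal Y_\sigma$, so $a_Z=\la b_Z,\cdot\ra/m_Z$ when $\sigma\ne\emptyset$. Let
\[K_\sigma=\{v\in E_\sigma:\ \la v,v\ra=-m_S,\ \text{ all }s_Y\ge0,\ \text{ all }a_Z\ge0\}.\]
On $K_\sigma$ we have $s_Y\le s_S=1+O(1/R)$. So $K_\sigma$ is a compact convex polytope in hyperbolic space of curvature $-1/m_S$. If $\tau\subset\sigma$ then $K_\tau$ is a face of $K_\sigma$. On this face $a_Z=a_{Z'}$, where $Z'$ is the piece of $\tau$ containing $Z$.

Let $\mathcal X$ be the union of the \emph{cells} $\T^\sigma\times K_\sigma$. For $\delta\in[0,1]$, give each cell the quadratic form
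\begin{equation}\label{metric}\la dv,dv\ra+\sum_Z\varphi_Z^2\,g_Z,\qquad\varphi_Z=\sqrt{a_Z^2+\delta^2},\end{equation}
summed over the pieces of $\sigma$. By Proposition \ref{core}(4), these forms agree where cells meet. Let $d_\delta$ be the path pseudometric and $X_\delta$ the associated metric space. Then $d_\delta$ decreases to $d_0$ as $\delta\to0$. The space $X(S)$ will be a rescaling of $X_0$.

The group $\MCG(S)$ acts cocompactly on $\mathcal X$ and preserves each $d_\delta$. Also $\mathcal X$ deformation retracts to $\T_S\times\{b_S\}$, so it is contractible. Write $\tau(v)$ for the union of the $\partial Y$ with $s_Y(v)>0$, and $\N_\alpha$ for the image of $\{\ell_\alpha=\eps\}\subset\mathcal X$ in $X_\delta$.

\begin{lem}\label{cell}
In \eqref{metric}, omit any of the factors and replace the others by interiors of smoothings. Where the remaining $\varphi_Z$ are positive, the result is a locally convex region in a Riemannian manifold. Its sectional curvature is at most $0$, and at most $-1/m_S$ if $\delta=0$. Local convexity survives a conformal change by a function on the factors.
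\end{lem}

\begin{proof}
For $\sigma=\emptyset$ use Proposition \ref{core}(1). Otherwise, on the hyperboloid,
\[\nabla a_Z=\frac{b_Z}{m_Z}+\frac{a_Z}{m_S}v,\qquad\Hess a_Z=\frac{a_Z}{m_S}\la\cdot,\cdot\ra,\qquad\la\nabla a_Z,\nabla a_{Z'}\ra\ge\frac{a_Za_{Z'}}{m_S}.\]
The warped product formula gives the curvature bounds. Along a geodesic with velocities $\zeta_Z$ in the factors, $v''$ is a multiple of $v$ plus $\sum a_Z|\zeta_Z|^2b_Z/m_Z$. A conformal change only adds a multiple of $v'$. So each $a_Z$ satisfies a homogeneous linear differential equation of second order. While the $a_Z$ are non-negative, each $s_Y$ with $Y\ne S$ is a supersolution of such an equation. Hence these functions are non-negative on a short geodesic if they are so at its ends.
\end{proof}

\section{Curvature at the corners}\label{sec:corners}

This section proves that $X_\delta$ is $\CAT(0)$ for $\delta>0$. In view of Lemma \ref{improve}, the task is to find some upper curvature bound near each point. We exhibit the space as a union of faces of a polyhedron, and reach it from the polyhedron by repeated Reshetnyak gluing.

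Fix $\delta>0$ and a point $(x_0,v_0)\in\mathcal X$, and pass to a smoothing at $x_0$. Let $\psi$ be the sum of the $\ell_\alpha$ with $\ell_\alpha(x_0)=\eps$. For small $p>0$, let $\mathcal X_p$ be a neighbourhood of the point, with the smoothed metric \eqref{metric} multiplied by $e^{2p\psi}$. This factor serves to make convexity strict.

\subsection{A polyhedral chart}
Let $o=(x,v)$ be any point of $\mathcal X_p$, and let $\sigma$ be the set of curves of length $\eps$ at $x$. Near $o$ the curves of $\tau(v)$ keep length $\eps$. As coordinates on $\T^{\tau(v)}$ modulo null twists, take $r_\alpha=\ell_\alpha-\eps$ for $\alpha\in\sigma-\tau(v)$, together with Fenchel--Nielsen coordinates $y_Z$ on the pieces of $\sigma$, centred at $x$. Let $g$ be the smoothed metric in these coordinates. By Proposition \ref{core}(4):
\begin{equation}\label{block}\text{on }\T^\tau,\ g\text{ is block diagonal, with one block for each piece of }\tau.\end{equation}
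We take our charts from finitely many compact ones, up to $\MCG(S)$. Then at $o$ the projections onto the $y_Z$ and $r_\alpha$ directions have uniformly bounded norm.

On the hyperboloid use a stereographic coordinate $z\in v^\perp$ centred at $v$. The metric is $e^{2u}\la dz,dz\ra$ with $u=O(|z|^2)$. A linear function vanishing on $v$ has the same sign at a point as on its coordinate $z$. So near $o$ the conditions $r_\alpha\ge0$, $s_Y\ge0$, $a_Z\ge0$ define a convex polyhedral cone $Q$ in the coordinates $(y,r,z)$.

For each $\alpha\in\sigma-\tau(v)$ choose an incident piece $Z$ and put $\varphi_\alpha=\varphi_Z$. Let $\bar\varphi$ denote the affine part of $\varphi$ at $z=0$. Thus $d\bar\varphi_Z$ is $a_Z(v)/\varphi_Z(v)$ times the linear function $a_Z$. The \emph{variables} are the curves of $\sigma-\tau(v)$ and the subsurfaces in $\mathcal Y_\sigma$. To them we attach the functions
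\[F_\alpha=\bar\varphi_\alpha r_\alpha,\qquad F_Y=\sqrt{m_Y}\,s_Y(z).\]
Near $o$ the space $\mathcal X_p$ is $Q_0$, where
\[Q_\eta=\{q\in Q:\ \min(F_\alpha,F_Y)\le\eta\ \text{ for all variables with }\alpha\in\partial Y\}.\]

Let $A$ be the diagonal matrix that multiplies $y_Z$ by $\varphi_Z$ and $r_\alpha$ by $\varphi_\alpha$. For a small constant $c'>0$ define a Riemannian metric near $o$ by
\[G=g(A\,\cdot,A\,\cdot)+e^{2u}\Big(\la dz,dz\ra+\sum_{\alpha\in\partial Y}\big(c'r_\alpha\,dF_Y^2-2c\,dF_\alpha\,dF_Y\big)\Big).\]
The sum vanishes on each cell, and on a cell $A$ is scalar on each block. So $e^{2p\psi}G$ restricts on $Q_0$ to the metric of $\mathcal X_p$.

Say two distinct variables are \emph{linked} if they are curves incident to a common piece, or overlapping subsurfaces, or a subsurface and one of its boundary curves. At $o$, consider the vectors $\partial/\partial F_\alpha$, made orthogonal to the $y$ directions, and the vectors $-b_Y/\sqrt{m_Y}$. Their Gram matrix is $\mathbf N+O(1/R)$, where $\mathbf N$ is uniformly bounded and positive definite, and
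\begin{equation}\label{mmatrix}\mathbf N_{jk}\le-c\ \text{ if $j,k$ are linked},\qquad\mathbf N_{jk}=0\ \text{ for all other }j\ne k.\end{equation}
For two curves, this is seen on the face where all the other $r$ vanish. There the $2\times2$ submatrix is inverse to the Gram matrix of the two gradients, so \eqref{block} and Proposition \ref{core}(3) apply. The remaining vector $b_S/\sqrt{m_S}$ has square $-1$, and its other products are $O(1/R)$.

\subsection{Clusters}
Let $q\in Q$ be near $o$. A curve $\alpha$ is \emph{free} if $r_\alpha(q)>0$, and a subsurface $Y$ is \emph{free} if $s_Y(q)>0$. The \emph{active} variables are the free curves, and the free subsurfaces that have a free boundary curve. A \emph{cluster} is a connected component of the link graph on the free variables that contains a curve.

Fix a cluster $\J$. Its subsurfaces are its \emph{members}, and the pieces of $\sigma$ incident to its curves are \emph{inner}. A variable is \emph{remote} if it is neither in $\J$ nor linked to an element of $\J$. A variable that is neither remote nor in $\J$ is not free. The \emph{hull} $H$ is the subsurface formed by the members, inner pieces and curves of $\J$; it may be $S$. Let $\mathcal E$ be the union of the boundaries of the members and inner pieces. The \emph{gaps} are the components of $S-\mathcal E$ that lie in $H$ and are not inner pieces.

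\begin{lem}\label{cluster}
\begin{enumerate}
\item Each gap lies properly in a member, and each member lies properly in $H$.
\item The gaps are remote, and so is $H$ unless $H=S$. Any variable in their boundary is linked to $\J$ and is not free.
\item A remote subsurface contains $H$, is disjoint from $H$, or lies in a gap.
\end{enumerate}
\end{lem}

\begin{proof}
Each variable in $\mathcal E$ is in $\J$ or linked to it, and the boundaries of $H$ and of the gaps lie in $\mathcal E$. A curve of $\J$ is interior to $H$ and is incident only to inner pieces, so it bounds neither $H$ nor a gap. A gap lies in each member that it meets, and it meets at least one. So $H$ and the gaps are linked to nothing in $\J$, whereas every member is linked to something in $\J$. This gives (1) and (2).

Let $Y$ be remote, and suppose it contains a member or an inner piece. Any curve of $\J$ incident to $Y$ is interior to $Y$. A member that overlaps a member inside $Y$, or has a boundary curve interior to $Y$, meets $Y$ and does not contain it. Such a member must lie in $Y$. Following links, we get $H\subseteq Y$.

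Suppose instead that $Y$ contains no member or inner piece. If $P$ is one of these and a curve of $\partial P$ were interior to $Y$, then $P$ would overlap $Y$. So $Y$ lies in a component of $S-\mathcal E$, and (3) follows.
\end{proof}

The \emph{descent vector} of $F_j$ at $q$ is the minimizer of $\frac12G(w,w)+dF_j(w)$ over the tangent cone of $Q$. Conformal changes only rescale it. Call a vector \emph{facial} if it is annihilated by $dF_k$ for each variable $k$ that is not free.

\begin{lem}\label{descent}
There is $c_1>0$, depending only on $S,c_0,c$, with the following property. Let $q$ be close to $o$, let $j$ be active, with cluster $\J$, and let $w$ be the descent vector of $F_j$. Then:
\begin{enumerate}
\item $G(w,\cdot)=-dF_j$ on facial vectors;
\item $dF_k(w)\le0$ for every active $k$;
\item as $q\to o$ with the same free variables, $w$ converges. In the limit, $-dF_k(w)\in[c_1,1/c_1]$ for $k\in\J$, and $dF_k(w)=0$ for all other $k$ except the gaps and $H$. Moreover $a_Z(w)=O(1/R)$ for inner pieces, and $a_Z(w)=0$ for the other pieces.
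\end{enumerate}
\end{lem}

\begin{proof}
For now we let $z$-components range over all of $E_\sigma$, extending $G$ and the $dF_k$ by the same linear formulas. Consider the span of the $y$ directions, the $\partial/\partial r_\alpha$ for $\alpha\in\J$, and the $b_Y$ for $Y$ a member, a gap or $H$. Let $w_j$ be the vector in this span for which
\[\Lambda=G(w_j,\cdot)+dF_j\]
vanishes on the span.

By \eqref{mmatrix}, the restriction of $\mathbf N$ to $\J$ is irreducible and positive definite, with non-positive off-diagonal entries. So its inverse has positive entries. By Lemma \ref{cluster}(2), for $R$ large and $q$ close to $o$, the vector $w_j$ exists and has $-dF_k(w_j)\in[c_1,1/c_1]$ for $k\in\J$. Its normalized components along the gaps and $H$ are $O(1/R)$. By \eqref{mmatrix} again, $\Lambda$ is positive in the direction of any variable that is linked to $\J$ but is not in it.

\emph{The form $\Lambda$ vanishes on $b_S$ and in all remote directions.} For a gap $W$, the equation $\Lambda(b_W)=0$ reads $\la w_j,b_W\ra=0$. If $Y\subseteq W$ then $\la w_j,b_Y\ra=(m_Y/m_W)\la w_j,b_W\ra=0$, and the same product vanishes if $Y$ is disjoint from $H$. In particular $a_Z(w_j)=0$ for each piece that is not inner. Hence $dF_\alpha(w_j)=0$ for each curve $\alpha\notin\J$, and so $\Lambda(b_Y)=0$ for these $Y$.

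If $Y\supseteq H$, then $\la w_j,b_Y\ra=\la w_j,b_H\ra$, and $a_Z(b_Y)=a_Z(b_H)=1$ for each inner piece $Z$. So $\Lambda(b_Y)=\Lambda(b_H)=0$. By Lemma \ref{cluster}(3) this covers $b_S$ and all remote subsurfaces.

By \eqref{block}, $w_j$ has $y$-components only in inner pieces. A remote curve $\beta$ is not incident to these, and it bounds no member, gap or hull. So \eqref{block} gives $\Lambda(\partial/\partial r_\beta)=0$. We conclude that
\begin{equation}\label{kkt}G(w_j,\cdot)=-dF_j+\sum\nu_k\,dF_k,\qquad\nu_k>0,\end{equation}
summed over the variables linked to $\J$ but not in it.

\emph{The vector $w_j$ satisfies the inequalities of the tangent cone.} Let $n_Y$ be its coefficient of $b_Y$. For a member, $n_Y$ is positive and comparable to $m_Y^{-1/2}$. The equations on $b_W$ and $b_H$ give
\[n_W=-n_H-\sum_{Y\supset W}n_Y,\qquad n_H\Big(\la b_H,b_H\ra-\sum_Wm_W\Big)=-\theta-\sum_Yn_Y\Big(m_Y-\sum_{W\subset Y}m_W\Big).\]
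Here $Y$ ranges over members and $W$ over gaps. The term $\theta$ is a non-negative combination of the numbers $r_\alpha\,d\bar\varphi_\alpha(b_H)\ge0$ with $\alpha\in\J$, and it tends to $0$ with $r$. Thus $n_H\le0$ if $H\ne S$. In all cases $n_H=O(1/R)\,m_H^{-1/2}$, which is much smaller than each $n_Y$, so $n_W<0$. Hence no function $s_Y$ that vanishes at $q$ is decreased. Also $a_Z(w_j)=O(1/R)$.

It remains to consider an inner piece $Z$ with $a_Z(q)=0$. If $Z$ lies in a member, then $a_Z(w_j)=n_H+\sum_{Y\supseteq Z}n_Y>0$. If not, every free subsurface containing $Z$ contains $H$. A piece $Z'$ in a member would then have $a_{Z'}(q)<0$, so there are no members. In that case the inner pieces lie in one piece of $\tau(v)$, so their functions $a$ all vanish at $v$. Then $\theta=0$ and $n_H=0$, and so $a_Z(w_j)=0$.

\emph{Returning to $v^\perp$.} We have $G(v,\cdot)=e^{2u}\la v,\cdot\ra-\sum\theta_YdF_Y$, where $\theta_Y=ce^{2u}\sum_{\alpha\in\partial Y}dF_\alpha(v)$. These numbers are non-negative, tend to $0$ with $r$, and vanish unless $Y$ has a free boundary curve. Evaluating \eqref{kkt} on $v$ shows that $\la w_j,v\ra\le0$, and that this product tends to $0$ with $r$. Put
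\[v'=-v+\sum_{Y\text{ active}}\theta_Yw_Y.\]
Then $\la v',v\ra$ is close to $m_S$, so $w=w_j+tv'$ has $z$-component in $v^\perp$ for some $t\ge0$ that tends to $0$ with $r$.

Each of $w_j$, $w_Y$ and $-v$ satisfies (2) and the inequalities of the tangent cone, so $w$ does too. On tangent vectors, $G(w,\cdot)+dF_j$ is a non-negative combination of forms $dF_k$, with $k$ not free and linked to some cluster. Such a $k$ is not a gap or hull of any cluster: those have no free boundary curve, and by Lemma \ref{cluster} they overlap no free subsurface. So $dF_k(w)=0$. These are the Karush--Kuhn--Tucker conditions, so $w$ is the descent vector, and (1)--(3) follow.
\end{proof}

\subsection{Convexity and gluing}

\begin{lem}\label{convex}
For large $C$, and near $o$, the function $F_j+CF_j^2$ is locally convex on $(Q,e^{2p\psi}G)$ on the open set where $j$ is active.
\end{lem}

\begin{proof}
Use the coordinates $z$ and $\hat x=(\bar\varphi_Zy_Z,\ \bar\varphi_\alpha r_\alpha)$. In them $Q$ is still polyhedral and each $F_k$ is linear. For constant vectors write
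\[\Gamma(X,w)=G(\nabla_XX,w)=\partial_XG(X,w)-\tfrac12\partial_wG(X,X).\]
Along a geodesic $\gamma$ of $Q$, the coordinate derivatives $\gamma'$ and $\gamma''$ are facial almost everywhere. The acceleration has non-positive product with the descent vector $w$. So Lemma \ref{descent}(1) gives $(F_j\circ\gamma)''\ge\Gamma(\gamma',w)$. The same holds for the conformal metric.

We first show that $\Gamma(X,w)\ge0$ at $o$, where $X=(\chi,\zeta)$ is facial and $w=(w_x,w_z)$ is a limit as in Lemma \ref{descent}(3). Write $\dot A=d\log A$. To first order at $o$, the metric $G$ is a constant plus
\[(\partial_{A^{-1}\hat x}\,g)(d\hat x,d\hat x)+c'\sum\varphi_\alpha^{-1}F_\alpha\,dF_Y^2-2g\big(\dot A(dz)\hat x,d\hat x\big).\]
Work on the face of $\T_S$ where the curves that are not free have length $\eps$. By Lemma \ref{descent}(1), $w_x=-\sum_{\alpha\in\J}\beta_\alpha\nabla r_\alpha$, with gradients taken for $g$ in this face. Here $\beta_\alpha=-c\sum_{\partial Y\ni\alpha}dF_Y(w)$, plus $1$ if $j=\alpha$. Therefore
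\begin{align*}\Gamma(X,w)={}&\sum_{\alpha\in\J}\frac1{\varphi_\alpha}\Big(\beta_\alpha\Hess r_\alpha(\chi,\chi)+c'\sum_{\partial Y\ni\alpha}\big(X_\alpha X_Yw_Y-\tfrac12w_\alpha X_Y^2\big)\Big)\\&+g(\dot A(\zeta)w_x,\chi)-g(w_x,\dot A(\zeta)\chi)-g(\dot A(w_z)\chi,\chi),\end{align*}
where in this proof $X_k=dF_k(X)$ and $w_k=dF_k(w)$.

This expression splits over the blocks of \eqref{block}. By Lemma \ref{descent}(3), only blocks containing curves of $\J$ contribute. In such a block all the $\varphi$ have a common value at $o$, all $\beta_\alpha\ge0$, and some $\beta_\alpha\ge cc_1$. Let $\chi_0$ be the norm of $\chi$ in the block. Let $\zeta_0^2=\sum X_Y^2$, summed over the $Y$ with a boundary curve interior to the block.

The first two terms of the second line cancel if $\dot A(\zeta)$ is scalar on the block. For two pieces in the block, $a_Z(\zeta)-a_{Z'}(\zeta)$ is a sum of terms $\pm X_Y/\sqrt{m_Y}$, where $Y$ contains just one of them. So it is $O(\zeta_0/R)$. By Proposition \ref{core}(2), the contribution of the block is at least
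\[\frac1\varphi\Big(\big(c_0cc_1-\tfrac{C_1}R\big)\chi_0^2+\tfrac12c'c_1\zeta_0^2-C_1\big(c'+\tfrac1R\big)\chi_0\zeta_0\Big),\]
with $C_1$ depending only on $S,\eps,c$. This is non-negative if $c'$ is small and then $R$ is large. These choices are independent of $o$, $\delta$, $p$ and the smoothing.

For the conformal metric, $\Gamma(X,w)$ is replaced by
\[\Gamma(X,w)-2p\,d\psi(X)\,dF_j(X)-p\,d\psi(w)\,G(X,X).\]
By Proposition \ref{core}(3) we have $d\psi(w)<0$. So after adding $2C\,dF_j(X)^2$ we obtain a positive definite form on facial vectors. This persists near $o$, for each of the finitely many sets of free variables.
\end{proof}

\begin{lem}\label{rough}
A neighbourhood of $o$ in $\mathcal X_p$ is $\CAT(\kappa')$ for some $\kappa'$, and each set $\{r_\alpha=0\}$ is convex in it.
\end{lem}

\begin{proof}
Choose $\kappa'$ so that $Q$ is $\CAT(\kappa')$ near $o$. Where $j$ is active, follow the downward gradient flow of $F_j+CF_j^2$, stopped at a given level. By Lemma \ref{convex}, this locally retracts $Q$ onto the sublevel set without increasing lengths. If $\alpha\in\partial Y$ and $\min(F_\alpha,F_Y)>0$, then both variables are active. So by Lemma \ref{descent}(2) the flow never increases this minimum. Hence, in any subset of $Q$ defined by some of the inequalities $\min(F_\alpha,F_Y)\le\eta$, sublevel sets of active variables are locally convex.

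Fix $\eta>0$ and impose the inequalities defining $Q_\eta$ one curve at a time. The step for $\alpha$ replaces the current set $Q'$ by
\[\big(Q'\cap\{F_\alpha\le\eta\}\big)\ \cup\ \big(Q'\cap\{F_Y\le\eta\text{ for all $Y$ with }\alpha\in\partial Y\}\big).\]
Nothing changes near a point with $F_\alpha<\eta$. At any other point, each variable here that takes the value $\eta$ is active. So both sets are locally convex in $Q'$, and Reshetnyak's gluing theorem applies. By induction $Q_\eta$ is locally $\CAT(\kappa')$ on a fixed neighbourhood of $o$.

In the coordinates $(\hat x,z)$, each $Q_\eta$ is star-shaped about $o$. By Lemma \ref{ball}, a ball of radius independent of $\eta$ is $\CAT(\kappa')$. By Arzel\`a--Ascoli, the path metrics of the $Q_\eta$ converge on $Q_0$ to that of $Q_0$. This proves the first claim.

The function $F_\alpha+CF_\alpha^2$ is non-negative and is locally convex where it is positive, so it is convex. Its flow preserves $Q_0$ and retracts it onto $\{r_\alpha=0\}$. This proves the second.
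\end{proof}

\begin{thm}\label{cat0}
For $\delta>0$ the space $X_\delta$ is complete and $\CAT(0)$, and each $\N_\alpha$ is convex.
\end{thm}

\begin{proof}
By Lemma \ref{rough}, a short geodesic of $\mathcal X_p$ meets each $\{r_\alpha=0\}$ in an interval. So, apart from finitely many times, the set $\tau$ of curves of length $\eps$ is locally constant along it. Near such a time the geodesic lies in the convex set $\{\ell_\alpha=\eps,\ \alpha\in\tau\}$. That set is locally a region as in Lemma \ref{cell}, conformally changed, and so has curvature at most $O(p)$. By Lemma \ref{improve}, $\mathcal X_p$ is locally $\CAT(O(p))$.

Let $p\to0$, and then let the smoothing parameter $\lambda\to0$. Scaling the coordinates $(y,r,z)$ is uniformly Lipschitz, so Lemma \ref{ball} gives balls of a fixed radius throughout. Convexity of $\{r_\alpha=0\}$ passes to the limit, since midpoints converge. The space $X_\delta$ is complete for the same reason as $X_Z$. Thus it is locally $\CAT(0)$, and $\N_\alpha$ is locally convex.

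Any loop in $X_\delta$ is close to the image of a loop in $\mathcal X$, and hence homotopic to it. So $X_\delta$ is simply connected, and the Cartan--Hadamard theorem applies. Finally $\N_\alpha$ is closed, connected and locally convex, hence convex.
\end{proof}

\section{Proofs and consequences}

\subsection{Negative curvature in the limit}
Given $(x,v)\in\mathcal X$, call a piece $Z$ of $\tau(v)$ \emph{live} if $a_Z(v)>0$, and \emph{dead} otherwise. Let $x_Z\in X_Z$ be the component of $x$. Put $|v-v'|=\sup_Y|s_Y(v)-s_Y(v')|$.

\begin{lem}\label{limit}
A point of $X_0$ is determined by $v$ and the $x_Z$ for $Z$ live, and convergence to the point is equivalent to convergence of these data. The space $X_0$ is complete and $\CAT(0)$, and each $\N_\alpha$ is closed and convex.
\end{lem}

\begin{proof}
The coordinate $v$ is Lipschitz for $d_0$. Suppose $v'$ is close to $v$. Then $\tau(v')\supset\tau(v)$, and $a_{Z'}(v')\ge a_Z(v)/2$ for every piece $Z'$ inside a live piece $Z$. So $x_Z$ is Lipschitz along paths in this region. Conversely, moving first $v'$ to $v$ and then $x'$ to $x$ gives
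\[d_0\big((x',v'),(x,v)\big)\le C|v-v'|+C\sum_{Z\text{ live}}d(x'_Z,x_Z).\]
This proves the first claim. In a Cauchy sequence the coordinates $v$ have supports of bounded size, so they converge to a point of some $K_\tau$. The live $x_Z$ then converge because $X_Z$ is complete. Thus $X_0$ is complete, and it is $\CAT(0)$ by Theorem \ref{cat0} and the four-point condition.

For $o\in X_0$ put $\Sigma(o)=\{\alpha:o\in\N_\alpha\}$. It consists of $\tau(v)$, all curves in dead pieces, and the curves of length $\eps$ in live pieces. Hence
\begin{equation}\label{usc}\Sigma(o')\subset\Sigma(o)\quad\text{for $o'$ near $o$},\end{equation}
and so $\N_\alpha$ is closed. The $d_\delta$-midpoints of two points of $\{\ell_\alpha=\eps\}$ lie in $\N_\alpha$ and converge in $X_0$ to the midpoint. So $\N_\alpha$ is convex.
\end{proof}

\begin{prop}\label{catk}
The space $X_0$ is $\CAT(-1/m_S)$.
\end{prop}

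\begin{proof}
Let $X_Z^\circ\subset X_Z$ be the set where all curves are longer than $\eps$, and fix a point in each $X_Z^\circ$. For a multicurve $\sigma$ and a set $\mathcal D$ of its pieces, put
\[P(\sigma,\mathcal D)=\{v\in K_\sigma:a_Z>0\text{ for }Z\notin\mathcal D\}\times\prod_{Z\notin\mathcal D}X_Z^\circ,\]
with the metric \eqref{metric}. Map it to $X_\delta$, using the fixed points for the factors in $\mathcal D$. By Lemmas \ref{cell} and \ref{ball}, each of its points has a ball, of radius independent of $\delta$, that is $\CAT(0)$, and $\CAT(-1/m_S)$ if $\delta=0$.

For $\delta>0$ the image is locally convex. Indeed it is locally a slice of a warped product, which is open in the convex set $\bigcap_{\alpha\in\sigma}\N_\alpha$. So these balls embed isometrically in $X_\delta$, and in the limit they embed isometrically in $X_0$. Countably many of them cover all the $P(\sigma,\mathcal D)$. We check the hypothesis of Lemma \ref{improve} for this family.

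A geodesic $\gamma$ meets each $\N_\alpha$ in an interval. Let $t$ be an interior time other than the countably many endpoints of these intervals, and let $\gamma(t)=(x,v)$. Let $\mathcal D$ be its set of dead pieces. Let $\sigma$ consist of $\tau(v)$ and the curves of length $\eps$ in live pieces. Choose a filling pair of curves in each dead piece of positive complexity.

For $t'$ near $t$, the set $\Sigma(\gamma(t'))$ contains $\sigma$ and these pairs. Write $\gamma(t')=(x',v')$. Two intersecting curves in $\Sigma(\gamma(t'))$ must lie in one dead piece of $\tau(v')$. Since $\tau(v')\supset\tau(v)$, each dead piece of positive complexity is still a dead piece. Then $\tau(v')\subset\sigma$ by \eqref{usc}. By Lemma \ref{limit}, $\gamma(t')$ lies in a small ball of $P(\sigma,\mathcal D)$ about $\gamma(t)$, as required.
\end{proof}

\subsection{The quasi-isometry}

\begin{thm}\label{main}
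Suppose $\xi(S)\geq2$. Then $\MCG(S)$ acts isometrically, with compact quotient, on a complete $\CAT(-1)$ space $X(S)$, and there is an equivariant quasi-isometry $\mathcal C^0(S)\to X(S)$.
\end{thm}

\begin{proof}
Let $X(S)$ be $X_0$ with distances divided by $\sqrt{m_S}$. By Lemma \ref{limit} and Proposition \ref{catk} it is complete and $\CAT(-1)$. The quotient is compact because that of $\mathcal X$ is.

For a curve $\alpha$ there is a unique $v\in K_\alpha$ at which every $a_Z$ vanishes. The set $\T^\alpha\times\{v\}$ maps to a single point $\iota(\alpha)$. The map $\iota$ is equivariant. It is Lipschitz because the curve graph has finitely many orbits of edges, and it is coarsely onto by cocompactness.

For the lower bound, assign to $(x,v)\in\mathcal X$ a curve whose length at $x$ is at most the Bers constant $L$. Curves of length at most $2L$ on one surface are a bounded distance apart. So it suffices to find $\eta>0$ such that, along any path in $\mathcal X$ of $d_0$-length at most $\eta$, some curve keeps length at most $2L$.

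Choose $s_0>0$ so that all $a_Z\ge\frac12$ whenever $s_Y\le2s_0$ for all $Y\neq S$. If some such $s_Y$ starts above $s_0$, it stays positive for small $\eta$, and $\partial Y$ keeps length $\eps$. Otherwise the path projects to a path of $g_S$-length at most $2\eta$ in $\T_S$. As $\eps$ is small, a curve $\beta$ of length at most $2L$ crosses no short curve. So $d\ell_\beta$ has the same norm for $g_S$ as for $h_S$, and this norm is bounded by cocompactness. For small $\eta$, a curve that starts with length at most $L$ therefore keeps length at most $2L$.
\end{proof}

\subsection{Axes, laminations and subgroups}

\begin{cor}\label{axes}
The action on $X(S)$ is non-elementary and acylindrical. Each pseudo-Anosov preserves a unique geodesic line, and translates along it by its stable length on $\mathcal C^1(S)$, up to a factor bounded in terms of $S$. Each finite or reducible subgroup fixes a point.
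\end{cor}

\begin{proof}
The action on the curve graph is non-elementary, pseudo-Anosovs have positive stable length \cite{MM99}, and the action is acylindrical \cite{Bow08}. These properties are carried over by $\iota$, which changes stable lengths by a bounded factor. In a complete $\CAT(-1)$ space two boundary points are joined by a unique line, and a group with bounded orbits fixes their circumcentres.
\end{proof}

\begin{cor}\label{bdry}
The ending lamination space $\mathcal{EL}(S)$ has a compatible metric whose cross-ratio is preserved exactly by $\MCG(S)$. Every convex cocompact subgroup of $\MCG(S)$ acts on a complete $\CAT(-1)$ space with orbit map a quasi-isometric embedding.
\end{cor}

\begin{proof}
The boundary of the curve graph is $\mathcal{EL}(S)$ \cite{Kla}, so the same holds for $X(S)$. On the boundary of a $\CAT(-1)$ space, $e^{-(\cdot|\cdot)_o}$ is a metric whose cross-ratio is independent of $o$ \cite{Bourdon}. A finitely generated subgroup is convex cocompact exactly when its orbit map to the curve graph is a quasi-isometric embedding \cite{KL,Ham}.
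\end{proof}

\end{document}
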